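\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\WF}{\operatorname{WF}}

\begin{document}
\title[Optimal lower bounds without genericity]{Resonances for perturbations of convex co-compact manifolds: optimal lower bounds without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,g)$ agree outside a compact set with a convex co-compact hyperbolic manifold $X_0\neq\HH^{n+1}$, where $n\geq2$. We prove that either the whole complement of the convex core of $X_0$ embeds isometrically in $X$, or the resolvent has at least $cr^{n+1}$ poles in the real interval $[-r,0]$ for all large $r$. This is the order of the upper bound for the entire disc of radius $r$. There is no genericity, sign, size or volume assumption on the perturbation. In dimension three we deduce that every such metric has resonance counting function comparable to $r^3$.
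\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

On a manifold of dimension $n+1$ with hyperbolic ends, the number $N_g(r)$ of resolvent resonances in a disc of radius $r$ is $O(r^{n+1})$ \cite{CV,B1}. It is natural to ask which metrics attain this order. Some exception is necessary, because odd-dimensional hyperbolic space has no resonances.

Borthwick, Christiansen, Hislop and Perry \cite{BCHP} showed that
\[
\limsup_{r\to\infty}\frac{\log N_g(r)}{\log r}=n+1
\]
for generic compactly supported perturbations of any metric hyperbolic near infinity. In odd dimensions their generic set is a dense $G_\delta$ obtained from pluripotential theory, and the argument does not decide whether a given metric belongs to it. Our purpose is to prove the full bound $N_g(r)\geq cr^{n+1}$ for individual metrics, under a geometric condition which any curvature in the ends guarantees.

We first describe the setting. Let $G$ be a nontrivial, torsion-free, convex co-compact group of orientation-preserving isometries of $\HH=\HH^{n+1}$, with noncompact quotient $(X_0,g_0)$. Denote by $\Lambda\subset S^n$ its limit set, by $\Omega$ the complement of $\Lambda$, by $C\subset\HH$ the convex hull of $\Lambda$, and by $d_C$ the distance to $C$. Set
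\[
M=G\backslash\Omega,\qquad Y_r=G\backslash\{d_C>r\}.
\]
Thus $Y_0$ is the complement of the convex core. A \emph{compact perturbation} of $X_0$ is a complete connected Riemannian manifold $(X,g)$ together with an isometric embedding $\iota:Y_r\to X$, for some large $r$, whose image has compact complement. The topology of $X$ may differ from that of $X_0$. In \cite{BCHP} such manifolds are called strongly hyperbolic near infinity. We say that $(X,g)$ is \emph{hyperbolic outside the core} if $\iota$ extends to an isometric embedding of $Y_0$.

Resonances are the poles of the continuation of $(\Delta_g-s(n-s))^{-1}$, and $N_g(r)$ counts those with $|s-n/2|\leq r$, with multiplicity. For surfaces, optimal lower bounds go back to Guillop\'e and Zworski \cite{GZ}. In higher dimensions, trace formulas count scattering resonances instead. By Guillarmou \cite{Gu}, their counting function is
\begin{equation}\label{eq:sc}
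N_g^{\rm sc}(r)=N_g(r)+\sum_{k\leq r}\dim\ker P_k+O(1),
\end{equation}
where $P_k$ is the conformally covariant (GJMS) operator of order $2k$ on $M$. Extending work of Perry \cite{Pe}, Borthwick \cite[Theorem 1.3]{B1} proved that
\begin{equation}\label{eq:borth}
N_g^{\rm sc}(r)\geq c\,\mathcal V(X,g)\,r^{n+1},\qquad
\mathcal V(X,g)=\begin{cases}|\text{0-Vol}(X,g)|,&n\text{ odd},\\ |\chi(\overline X)|,&n\text{ even},\end{cases}
\end{equation}
where 0-Vol is the renormalized volume. This was known to bound $N_g$ only where the kernels in \eqref{eq:sc} could be controlled, for instance when $M$ has constant nonpositive curvature \cite{GN}. The problem of estimating them on general quotients is raised in \cite{Gu}. Sharp counting results are also known for models that separate variables \cite{B2,B3,BP}. For Euclidean potentials, the generic theory started in \cite{Ch} has led to sharp constants \cite{DV,Cu}.

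Our main result is the following.

\begin{theorem}\label{thm:real}
Let $n\geq2$ and let $(X,g)$ be a compact perturbation of $X_0$ which is not hyperbolic outside the core. Then there is $c>0$ such that, for all large $r$, the real interval $[n/2-2r,\,n/2-r]$ contains at least $cr^{n+1}$ resolvent resonances.
\end{theorem}

\begin{theorem}\label{thm:all}
Let $n\geq2$ and let $(X,g)$ be a compact perturbation of $X_0$. Then $N_g(r)\asymp r^{n+1}$ as $r\to\infty$ in each of the following cases:
\newline(i) $(X,g)$ is not hyperbolic outside the core.
\newline(ii) $\mathcal V(X,g)\neq0$.
\newline(iii) $\dim X=3$, with no further hypothesis.
\end{theorem}

\begin{corollary}\label{cor:open}
Let $n\geq2$ and let $K\subset X_0$ be a compact set with an interior point outside the convex core. Among the metrics equal to $g_0$ off $K$, with the $C^\infty$ topology, Theorem \ref{thm:real} applies to an open dense set.
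\end{corollary}

\begin{remark}
Theorem \ref{thm:real} applies to arbitrarily small perturbations supported in an arbitrarily small ball in an end, including volume-preserving ones. It is indifferent to the vanishing of $\mathcal V$, in which case \eqref{eq:borth} gives nothing even for scattering resonances.
\end{remark}

\begin{remark}
We do not treat perturbations of $\HH^{n+1}$ itself, or hyperbolic ends that do not come from a convex co-compact quotient. For $n\geq3$ we also leave open the case in which (i) and (ii) both fail.
\end{remark}

The proof follows the number of negative eigenvalues of the normalized scattering operator along the real axis, as Lax and Phillips \cite{LP} followed eigenvalues to find purely imaginary poles for obstacles. At $s=n/2+k$ this operator is $P_k$, whatever the perturbation, and we show that $P_k$ has only $o(k^n)$ nonpositive eigenvalues. Between these points the perturbation contributes a term with a factor $\sin\pi(s-n/2)$. If this term dominates on a space of dimension $ck^n$, that many eigenvalues must cross zero near $n/2+k$, and each crossing is a resonance.

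To show that it dominates, we use the local boundary rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV}: the outermost curvature changes some arbitrarily short travel times. It therefore produces a high-frequency echo of large rank with almost no delay. A Harnack-type estimate carries this information from the vicinity of the critical line to the real axis.

Section \ref{sec:scat} reduces the problem to counting negative eigenvalues. Section \ref{sec:gjms} treats $P_k$ and proves Theorem \ref{thm:all}(ii). Section \ref{sec:echo} constructs the echo, and Section \ref{sec:real} completes the proofs. The function-theoretic estimate is in the appendix.

\section{The scattering operator on the real axis}\label{sec:scat}

We use the parameter $\nu=s-n/2$ and write $R_g(\nu)=(\Delta_g-n^2/4+\nu^2)^{-1}$. Subscripts $0$ and $\HH$ refer to $X_0$ and $\HH$. The pairing $(\cdot,\cdot)$ is bilinear.

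Let $x$ be a boundary defining function. The Poisson operator $E_g(\nu)$ sends $F$ to the solution with leading terms $x^{n/2-\nu}F+x^{n/2+\nu}S_g(\nu)F$. The kernels of $E_g$ and $S_g$ are the boundary values of $2\nu\,x'^{-s}R_g$ and $2\nu\,(xx')^{-s}R_g$. Put
\begin{equation}\label{eq:Q}
Q_g(\nu)=4^{\nu}\frac{\Gamma(\nu)}{\Gamma(-\nu)}S_g(\nu).
\end{equation}
We recall the following facts for real $\nu>n/2$ from \cite{JS,GrZ,Gu}.
\begin{itemize}
\item $Q_g(\nu)$ is a self-adjoint pseudodifferential operator with principal symbol $|\xi|^{2\nu}$. Multiplied on both sides by $(1+\Delta_M)^{-\nu/2}$, it becomes an analytic family of the form identity plus compact.
\item At an integer $k$ it equals the differential operator $P_k$, which is $\Delta^k$ in flat conformal charts and does not depend on the perturbation.
\item If $\nu$ is not an integer, the multiplicity of $n/2-\nu$ as a resolvent resonance is at least $\dim\ker Q_g(\nu)$ \cite[Theorem 1.1]{Gu}.
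\end{itemize}

On $\HH$, boundary data are conformal densities of weight $\nu-n/2$, and the form $q_\nu(f,f')=(Q_\HH(\nu)f,\overline{f'})$ is M\"obius invariant. In any stereographic chart containing the supports of $f$ and $f'$,
\begin{equation}\label{eq:flat}
q_\nu(f,f')=\int|\xi|^{2\nu}\,\widehat f\;\overline{\widehat{f'}}\,d\xi .
\end{equation}
On the round sphere, the kernel of $S_\HH(\nu)$ off the diagonal is
\begin{equation}\label{eq:kernel}
\pi^{-n/2}\frac{\Gamma(n/2+\nu)}{\Gamma(\nu)}|\zeta-\zeta'|^{-n-2\nu}.
\end{equation}
For $\nu>n/2$ the operators $R_0$, $E_0$, $S_0$ are obtained from those of $\HH$ by summing over $G$.

Let $I_k$ be the number of eigenvalues of $P_k$ in $(-\infty,0]$.

\begin{lemma}\label{lem:cross}
Let $k>n$ be an integer and $|\nu-k|<1/2$. If $Q_g(\nu)$ has at least $m$ negative eigenvalues, there are at least $m-I_k$ resonances strictly between $n/2-k$ and $n/2-\nu$.
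\end{lemma}

\begin{proof}
The min-max values of the bounded family above are continuous in $\nu$. For $I_k<j\leq m$, the $j$th one is positive at $k$ and negative at $\nu$, so it vanishes in between. The dimensions of the kernels at intermediate points thus add up to at least $m-I_k$.
\end{proof}

\section{Lower bounds from the conformal Laplacians}\label{sec:gjms}

In this section we prove:

\begin{proposition}\label{prop:index}
$I_k=o(k^n)$ as $k\to\infty$.
\end{proposition}

This fails for the round sphere. We will represent boundary data by Cauchy data on a spacelike hypersurface in a quotient of de Sitter space, and show that $P_k$ is positive on data of frequency at least $2k$. The hypersurface can be chosen with arbitrarily small volume. The duality between hyperbolic ends and de Sitter spacetimes is classical \cite{Sc}; for its role in scattering theory see \cite{Va}.

\subsection{A hypersurface of small volume}

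Realize $\HH$ and de Sitter space $dS$ in Minkowski space as the upper sheet of $\langle z,z\rangle=-1$ and as $\langle p,p\rangle=1$. A point $p\in dS$ determines the half-space $\{\langle z,p\rangle>0\}$ of $\HH$, and its ball at infinity $B_p\subset S^n$. If the half-space is at positive distance from $C$, then $\overline{B_p}\subset\Omega$.

\begin{lemma}\label{lem:convex}
For each $\varepsilon>0$ there is a closed, convex, $G$-invariant neighborhood $\mathcal K$ of $C$, with compact quotient, whose boundary is smooth, has shape operator $\mathsf B>0$, and satisfies $\int_{G\backslash\partial\mathcal K}\det\mathsf B<\varepsilon$.
\end{lemma}

\begin{proof}
For $0<\delta<1$, cover $\{d_C=\delta\}$ by finitely many $G$-orbits of open half-spaces at positive distance from $C$. This family is locally finite. Let $\vartheta$ be smooth and convex, zero on $(-\infty,0]$ and positive elsewhere, and set $f(z)=\sum_p\vartheta(\langle z,p\rangle)$, summed over the family. The Hessian of $\langle z,p\rangle$ is $\langle z,p\rangle$ times the metric, so $f$ is convex, with positive definite Hessian where $f>0$. For small $c>0$ the set $\mathcal K_\delta=\{f\leq c\}$ lies in $\{d_C<\delta\}$ and has all the stated properties except possibly the last.

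Pass to the Klein model and fix a compact set $\mathcal F$ whose translates cover $\{d_C\leq1\}$. The hyperbolic and Euclidean second fundamental forms are proportional, with a factor bounded above and below on $\mathcal F$. So the integral is at most a constant times the measure of the set $\mathcal N_\delta$ of Euclidean outer unit normals to $\mathcal K_\delta$ at points of $\mathcal F$.

As $\delta\to0$, the sets $\mathcal N_\delta$ accumulate only on the compact set $\mathcal N_0$ of outer normals to hyperplanes supporting $C\cup\Lambda$ at points of $C\cap\mathcal F$. No point of $C$ is extreme in $C\cup\Lambda$, so each such hyperplane touches in more than one point. The support function is therefore nondifferentiable on $\mathcal N_0$. Hence $\mathcal N_0$ has measure zero, and the measure of $\mathcal N_\delta$ tends to zero.
\end{proof}

Fix such a $\mathcal K$, and let $p(z)\in dS$ be its outer unit normal at $z\in\partial\mathcal K$. For small $t_0>0$, the map $(t,z)\mapsto p(z)\cosh t+z\sinh t$ is a local isometry into $dS$ from
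\[
(-t_0,\infty)\times\partial\mathcal K,\qquad -dt^2+|(\mathsf B\cosh t+\sinh t)\,dz|^2 .
\]
The corresponding closed balls lie in $\Omega$, and their radii are $O(e^{-t})$ as $t\to\infty$. Let $\widetilde\Sigma=\{t=0\}$ and $\Sigma=G\backslash\widetilde\Sigma$. Then $\Sigma$ is a closed Riemannian manifold of volume less than $\varepsilon$.

\subsection{From Cauchy data to boundary data}

Let $k$ be large and $q=q_k$. Regard densities as homogeneous functions on the future light cone, and set
\[
e_p(\zeta)=\langle p,\zeta\rangle_+^{k-n/2}/\Gamma(k-n/2+1).
\]
In a stereographic chart containing $\overline{B_p}$, let $y$ and $\eta$ be the center and radius of $B_p$. These are coordinates on $dS$, in which the metric is $(-d\eta^2+dy^2)/\eta^2$. At the point $y'$ of the chart we have $\langle p,\zeta\rangle=(\eta^2-|y'-y|^2)/2\eta$. The Bochner--Riesz formula gives
\begin{equation}\label{eq:bessel}
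\widehat{e_p}(\xi)=\eta^{n/2}|\xi|^{-k}J_k(\eta|\xi|)e^{-iy\cdot\xi}.
\end{equation}
In particular $p\mapsto e_p$ is annihilated by the Klein--Gordon operator
\[
\mathcal L=(\eta\partial_\eta)^2-n\eta\partial_\eta-\eta^2\textstyle\sum_j\partial_{y_j}^2+n^2/4-k^2 .
\]
Let $T\phi=\int e_p\,\phi(p)\,dp$. Since $|J_k|\leq1$, equations \eqref{eq:flat} and \eqref{eq:bessel} give
\begin{equation}\label{eq:tempered}
q(T\phi,T\phi)\leq C\|\phi\|_{L^2}^2
\end{equation}
uniformly in $k$, for $\phi$ supported in a fixed compact subset of the coordinate domain.

To compactly supported data $(u_0,u_1)$ on a spacelike hypersurface with future unit normal $\partial_t$, associate the density
\[
f[u_0,u_1]=\int(e_p\,u_1-u_0\,\partial_te_p).
\]
By Green's formula, the Cauchy data of a solution of $\mathcal Lu=0$ on two nearby hypersurfaces give the same density. On $\{\eta=1\}$, where $\partial_t=-\partial_\eta$,
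\begin{equation}\label{eq:cauchy}
|\xi|^k\widehat f=(2\pi)^{n/2}\Bigl[J_k(|\xi|)\,\widehat u_1+\bigl(|\xi|J_k'(|\xi|)+\tfrac n2J_k(|\xi|)\bigr)\widehat u_0\Bigr].
\end{equation}
Data on $\Sigma$ lift to $\widetilde\Sigma$ and give, by a locally finite sum, a density $F[u_0,u_1]$ on $M$. For fixed $k$ we have $J_k(x),J_k'(x)=O(x^{-1/2})$. A partition of unity and local well-posedness of the Cauchy problem then show that
\begin{equation}\label{eq:bounded}
F:H^{1/2}(\Sigma)\times H^{-1/2}(\Sigma)\to H^k(M)\quad\text{is bounded for each fixed }k.
\end{equation}
We will also use the charge $\ch(u,v)=\frac1{2i}\int(\overline v\,\partial_tu-u\,\partial_t\overline v)$, which is independent of the hypersurface for solutions.

\subsection{Positive frequency data}

Put $h=1/k$. We use the semiclassical calculus with wave front sets in the fiber-compactified cotangent bundle \cite[Appendix E]{DZ}. The principal symbol of $h^2\mathcal L$ is $-\tau^2+|\xi|_t^2-1$, with $\tau$ dual to $t$. Its roots in $\tau$ are real and distinct for $|\xi|_t>1$. The usual symbolic construction therefore gives
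\[
h^2\mathcal L=-(hD_t+A'(t))(hD_t-A(t))
\]
modulo $O(h^\infty)$ smoothing operators, microlocally in $|\xi|_t\geq5/4$ for small $|t|$. We take $A(t)\in\Psi_h^1(\Sigma)$ with kernel supported near the diagonal, and with a positive elliptic principal symbol which equals $(|\xi|_t^2-1)^{1/2}$ in that region. Write $A=A(0)$ and
\[
F_a=F[a,\,ih^{-1}Aa].
\]
For small $h$, the charge of these data is
\begin{equation}\label{eq:garding}
h^{-1}\Re(Aa,\overline a)\geq ch^{-1}\|a\|^2_{H_h^{1/2}}.
\end{equation}
Let $\mathcal A_k\subset C^\infty(\Sigma)$ be the orthogonal complement of the eigenfunctions of $\Delta_\Sigma$ with eigenvalue less than $4k^2$.

\begin{lemma}\label{lem:positive}
There is $c_n>0$ such that, uniformly for $a\in\mathcal A_k$ with $\|a\|_{H_h^{1/2}}=1$,
\[
(P_kF_a,\overline{F_a})=c_nh^{-1}\Re(Aa,\overline a)+O(1).
\]
\end{lemma}

\begin{proof}
Lift a fine partition of unity from $\Sigma$, and write the lift of $a$ as $\sum_ia_i$, with $a_i$ supported in a small compact set $U_i\subset\widetilde\Sigma$. Let $f_i=f[a_i,ih^{-1}Aa_i]$. Let $u_i$ solve $(hD_t-A(t))u_i=0$ for small $|t|$ with initial value $a_i$, and cut it off outside a small neighborhood of $U_i$.

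Since $\WF_h(a_i)\subset\{|\xi|\geq2\}$, we have $\mathcal Lu_i=O(h^\infty)$ in $C^\infty$. Moreover $\WF_h(u_i)$ lies on bicharacteristics which start over $U_i$ with $\tau>0$ and $|\xi|\geq2$. These statements are uniform in $a$. By \eqref{eq:tempered}, Green's formula may be applied to $u_i$ as though it were an exact solution, with errors $O(h^\infty)$ in the $q$-norm.

We have $(P_kF_a,\overline{F_a})=\sum q(f_i,f_j)$, where $i$ runs over representatives modulo $G$ and $j$ over all indices. Since $P_k$ is local, only a fixed finite set of pairs contributes. The charge decomposes in the same way, so it suffices to prove
\begin{equation}\label{eq:pair}
q(f_i,f_j)=c_n\ch(u_i,u_j)+O(1).
\end{equation}

\emph{Suppose that $U_i$ and $U_j$ meet.} Choose the chart so that $\{\eta=1\}$ is tangent to $\widetilde\Sigma$ at a common point. If the partition is fine enough, the Cauchy data $(v_0,v_1)$ of $u_i$ on $\{\eta=1\}$ have positive frequency and are $O(h^\infty)$ for Fourier variable $|\xi|\leq3k/2$. The function $v_0$ is bounded in $H_h^{1/2}$, and the factorization of $\mathcal L$ in these coordinates gives
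\[
v_1=i\omega(D)v_0+O(1)\ \text{ in }H_h^{-1/2},\qquad\omega=(|\xi|^2-k^2)_+^{1/2}.
\]
The same holds for $u_j$. Debye's expansion \cite{Ol} gives, uniformly for $|\xi|\geq3k/2$,
\[
J_k(|\xi|)=O(\omega^{-1/2}),\qquad\bigl|i\omega J_k(|\xi|)+|\xi|J_k'(|\xi|)\bigr|^2=\tfrac2\pi\,\omega\,(1+O(h)).
\]
Inserting this in \eqref{eq:cauchy} proves \eqref{eq:pair}, with $c_n=2(2\pi)^n/\pi$.

\emph{Suppose that $U_i$ and $U_j$ are disjoint.} Then $\ch(u_i,u_j)=O(h^\infty)$. Let $\theta(t)$ increase from $0$ to $1$ in a short interval of positive times. Green's formula gives $f_i=T\phi_i+O(h^\infty)$ with $\phi_i=[\mathcal L,\theta]u_i$.

Use a chart whose point at infinity is in $\Lambda$, so that it contains all our balls. By \eqref{eq:tempered} the kernel of the form $q(T\phi,T\phi')$ is $h$-tempered there. By invariance it is annihilated by $Z_p+Z_{p'}$ for every Killing field $Z$ of $dS$. Identify covectors at $p$ with tangent vectors $\Xi$. The symbols of the Killing fields are the components of $p\wedge\Xi$, so ellipticity confines the twisted wave front set of the kernel to
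\begin{equation}\label{eq:moment}
p\wedge\Xi=p'\wedge\Xi',
\end{equation}
including at fiber infinity. This relation forces $\Xi$ and $\Xi'$ to have comparable size, and $p\wedge\Xi$ is constant along bicharacteristics. Hence $q(T\phi_i,T\phi_j)=O(h^\infty)$, provided that \eqref{eq:moment} has no solution with
\[
p=p(z),\quad p'=p(z'),\quad z\neq z',\quad\langle\Xi,z\rangle>0,\quad\langle\Xi',z'\rangle>0 .
\]
Here we used that $\partial_t=z$ at $p(z)$.

Given such a solution, write $p'=\alpha p+\beta\Xi$ and $p=\alpha'p'+\beta'\Xi'$. Strict convexity gives $\langle p',z\rangle<0$, while $\langle p,z\rangle=0$. So $\beta<0$, and likewise $\beta'<0$. But then $\beta\,p\wedge\Xi=p\wedge p'=-\beta'\,p'\wedge\Xi'$ contradicts \eqref{eq:moment}.
\end{proof}

\begin{lemma}\label{lem:dense}
For large $k$, the set $\{F_a:a\in C^\infty(\Sigma)\}$ is dense in $H^k(M)$.
\end{lemma}

\begin{proof}
For $V\in H^{-k}(M)$, lifted to $\Omega$ as a density of the dual weight, put $w(p)=(e_p,V)$. This solves $\mathcal Lw=0$ on $(-t_0,\infty)\times\Sigma$. By duality with \eqref{eq:bounded}, its Cauchy data on $\Sigma$ lie in $H^{1/2}\times H^{-1/2}$ and depend continuously on $V$.

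If $V$ is smooth, $w$ and $\partial_tw$ are $O(e^{-(n/2+k)t})$, while the slices have volume $O(e^{nt})$. Letting $t\to\infty$ gives $\ch(w,w)=0$. By continuity this holds for all $V$.

Suppose now that $(F_a,\overline V)=0$ for all $a$. This says that $\partial_tw=-ih^{-1}A^*w$ on $\Sigma$, whence $\ch(w,w)=-h^{-1}\Re(Aw,\overline w)$. By \eqref{eq:garding} the Cauchy data of $w$ vanish, so $w=0$. In a chart, $\eta^{-n/2-k}w(\eta,\cdot)$ tends to a nonzero multiple of $V$ as $\eta\to0$. Hence $V=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
For large $k$, Lemma \ref{lem:positive}, \eqref{eq:garding} and \eqref{eq:bounded} give $(P_kF,\overline F)\geq c(k)\|F\|^2_{H^k}$, with $c(k)>0$, on the closure of $\{F_a:a\in\mathcal A_k\}$. By Lemma \ref{lem:dense}, the codimension of this closure is at most the number of eigenvalues of $\Delta_\Sigma$ below $4k^2$. Weyl's law gives $\limsup k^{-n}I_k\leq C_n\operatorname{Vol}(\Sigma)<C_n\varepsilon$, and $\varepsilon$ was arbitrary.
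\end{proof}

\begin{proof}[Proof of part (ii) of Theorem \ref{thm:all}]
Since $\dim\ker P_k\leq I_k$, the sum in \eqref{eq:sc} is $o(r^{n+1})$. The lower bound follows from \eqref{eq:borth}, and the upper bound is \cite[Theorem 1.1]{B1}.
\end{proof}

\section{Reflection from the outermost curvature}\label{sec:echo}

In this section $n\geq2$ and $(X,g)$ is not hyperbolic outside the core.

\subsection{A change in short travel times}

Let $r_0$ be the infimum of the $r>0$ for which $\iota$ extends to a local isometry $Y_r\to X$. Such extensions are unique, so $\iota$ extends to $Y_{r_0}$. We use the same letter for its lift to $\{d_C>r_0\}$.

\begin{lemma}\label{lem:outer}
The map $\iota$ embeds $Y_{r_0}$, and $r_0>0$. It extends continuously to $\{d_C=r_0\}$, and this set contains a point $z_0$ such that $g$ is not hyperbolic on any neighborhood of $\iota(z_0)$.
\end{lemma}

\begin{proof}
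Suppose that $\iota(y)=\iota(y')$. Choose a unit vector at this point whose preimages at $y$ and $y'$ both have nonnegative component along $\nabla d_C$. Along the two geodesics they generate, $d_C$ increases to infinity. These geodesics have the same image, and $\iota$ is injective far out, so they coincide. Thus $y=y'$. The hypothesis now gives $r_0>0$.

The hypersurface $\{d_C=r_0\}$ is $C^1$, so $\iota$ is locally Lipschitz up to it. Suppose that $g$ were hyperbolic near the image of each of its points. Near each such point $\iota$ would be the restriction of an isometry between hyperbolic balls. These local extensions agree, since each is obtained by continuing normal geodesics. By compactness $\iota$ would extend to some $Y_r$ with $r<r_0$, which is impossible.
\end{proof}

We identify $Y_{r_0}$ with its image. Consider the hyperplane that bisects orthogonally the shortest segment from $C$ to $z_0$. Let $\rho$ be the signed distance to it, positive at $z_0$, and let $\rho_0=r_0/2$. Then
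\begin{equation}\label{eq:rho}
\rho(z_0)=\rho_0,\qquad d_C\geq\rho+\rho_0\ \text{ on }\{\rho\geq0\}.
\end{equation}
Thus $\{\rho>\rho_0\}$ projects into $Y_{r_0}$. The ball $B$ at infinity of $\{\rho>0\}$ has closure in $\Omega$. Since $G$ acts properly on $\HH\cup\Omega$, the projection of $\{\rho>0\}$ to $X_0$ has bounded multiplicity.

We need the following result.

\begin{theorem}[{\cite[Theorem 1.1]{SUV}}]\label{thm:suv}
Let two metrics be given on a manifold with boundary of dimension at least three. Suppose that the boundary has positive second fundamental form at a point for both, and that the two distance functions agree on pairs of boundary points near that point. Then the metrics are isometric near that point, by a diffeomorphism fixing the boundary.
\end{theorem}

\begin{lemma}\label{lem:defect}
Every neighborhood of $z_0$ contains points $z_1,z_2\in\{\rho>\rho_0\}$ with $d_g(\iota z_1,\iota z_2)\neq d_\HH(z_1,z_2)$.
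\end{lemma}

\begin{proof}
Take $z'$ close to $z_0$ on the outward normal ray. The map $\exp_{\iota z'}\circ\,d\iota\circ\exp_{z'}^{-1}$ is a diffeomorphism near $z_0$, and it agrees there with $\iota$ on $\{\rho>\rho_0\}$. Pulling back $g$, we get a smooth metric near $z_0$ which equals the hyperbolic one for $\rho\geq\rho_0$. For both metrics the boundary of $\{\rho\leq\rho_0\}$ has principal curvatures $\tanh\rho_0>0$, so short geodesics between boundary points stay in $\{\rho\leq\rho_0\}$.

If the lemma failed, the boundary distance functions would agree near $z_0$ by continuity. Theorem \ref{thm:suv} would then make $g$ hyperbolic near $\iota(z_0)$, contrary to Lemma \ref{lem:outer}.
\end{proof}

\subsection{An echo of large rank}

On $L^2(Y_{r_0})$ define
\[
\mathcal B(\nu)=\nu\,\bigl(R_g(\nu)-R_0(\nu)\bigr).
\]
For either metric let $W(t)=\cos\bigl(t\sqrt{\Delta-n^2/4}\,\bigr)$. Then $\|W(t)\|\leq e^{nt/2}$, and
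\begin{equation}\label{eq:laplace}
\nu R(\nu)=\int_0^\infty e^{-\nu t}W(t)\,dt,\qquad\Re\nu>n/2 .
\end{equation}
For $\phi\in L^2(\HH)$ supported in $\{\rho>\rho_0\}$, let $\Phi\in L^2(Y_{r_0})$ be the sum of its $G$-translates. By \eqref{eq:laplace} and bounded multiplicity, there is $\sigma_0>n$ such that
\begin{equation}\label{eq:contraction}
|(\mathcal B(\nu)\Phi,\Phi')|\leq\|\phi\|\,\|\phi'\|,\qquad\Re\nu\geq\sigma_0 .
\end{equation}

Write the metric of $\HH$ as $d\rho^2+\cosh^2\!\rho\;g_{\HH^n}$, and let $D=(\Delta_{\HH^n}-(n-1)^2/4)^{1/2}$. We say that $\phi$ has \emph{bandwidth} $\beta$ if $\mathbf 1_{[0,\beta]}(D)\phi=\phi$.

\begin{proposition}\label{prop:echo}
For each $\varepsilon>0$ there are $\sigma\geq2\sigma_0$, $\kappa\geq2$, $c>0$ and $\rho_1>\rho_0$ with the following property. For every large $\mu$ there are $N\geq c\mu^n$ real functions $\phi_1,\dots,\phi_N$, supported in $\{\rho\geq\rho_1\}$ and of bandwidth $\kappa\mu$, such that $\|\sum t_j\phi_j\|\leq|t|$ for all $t\in\mathbb C^N$, and the matrix
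\[
b(\nu)=\bigl((\mathcal B(\nu)\Phi_i,\Phi_j)\bigr)_{i,j}
\]
satisfies $|\det b(\sigma+i\mu)|\geq e^{-\varepsilon\sigma N}$.
\end{proposition}

\begin{proof}
Choose $z_1,z_2$ from Lemma \ref{lem:defect}, and call their two distances $\ell<\ell'$. We take them so close to $z_0$ that $\ell'$ is less than $\varepsilon/2$ and much less than both injectivity radii there. Fix $\beta>0$ with $10\beta<\min(\ell,\ell'-\ell)$. Choose cutoffs $0\leq a_j\leq1$ with $a_j(z_j)=1$ and with small disjoint supports in some $\{\rho\geq\rho_1\}$, $\rho_1>\rho_0$. We arrange that on $\supp a_1\times\supp a_2$ the two distance functions are within less than $\beta$ of $\ell$ and $\ell'$ respectively.

\emph{Step 1: the first arrival.} Let $\nu=\sigma+i\mu$. Take $\theta\in C_c^\infty(\ell-2\beta,\ell+10\beta)$ with values in $[0,1]$, equal to one on $[\ell-\beta,\ell+9\beta]$. Put
\[
\Theta=a_1\int\theta(t)e^{-\nu t}W(t)\,dt\;a_2,
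\]
using the metric with the shorter distance. Finite propagation speed and \eqref{eq:laplace} give, in operator norm,
\begin{equation}\label{eq:first}
a_1\mathcal B(\nu)a_2=\pm\Theta+O(e^{-\sigma(\ell+9\beta)}),\qquad\|\Theta\|\leq1 .
\end{equation}

By the Hadamard parametrix, for fixed $\sigma$ and $\mu\to\infty$, the kernel of $\Theta$ is
\[
a_1(z)a_2(z')\,\nu^{n/2}e^{-\nu d(z,z')}\bigl(w_0(z,z')+O_\sigma(\mu^{-1})\bigr),
\]
with $w_0$ smooth and nonvanishing. So, for $\mu$ large depending on $\sigma$,
\[
\|\Theta\|_{\rm HS}^2\geq c_0e^{-2\sigma(\ell+\beta)}\mu^n,
\]
where $c_0$ is independent of $\sigma$.

We can also write $\Theta=a_1\psi\bigl(\sqrt{\Delta-n^2/4}\,\bigr)a_2$, where integration by parts gives
\[
|\psi(x)|\leq C\sigma^{n+2}e^{-\sigma(\ell-2\beta)}(1+|x-\mu|)^{-n-2}
\]
on the spectrum. The spectral projectors $\Pi_l$ for $x\in[l,l+1)$ satisfy $\|a_j\Pi_l\|_{\rm HS}^2\leq C(1+l)^n$ \cite{Ho}. Summing over $l$ and over the finitely many eigenvalues bounds the trace norm:
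\[
\|\Theta\|_1\leq C\sigma^{n+2}e^{-\sigma(\ell-2\beta)}\mu^n .
\]

Set $\alpha=e^{-\sigma(\ell+5\beta)}$. Fix $\sigma\geq2\sigma_0$ so large that $\alpha\|\Theta\|_1\leq\frac12\|\Theta\|^2_{\rm HS}$ for large $\mu$, that the error in \eqref{eq:first} is at most $\alpha/2$, and that $\alpha/8\geq e^{-\varepsilon\sigma}$. If $m$ singular values of $\Theta$ are at least $\alpha$, then $\|\Theta\|_{\rm HS}^2\leq m+\alpha\|\Theta\|_1$. Hence $m\geq c\mu^n$, with $c$ depending on $\sigma$. With $a=a_1+a_2$, it follows that $a\mathcal B(\nu)a$ has at least $c\mu^n$ singular values $\geq\alpha/2$.

\emph{Step 2: a real subspace.} The compact operator $a\mathcal B(\nu)a$ has a symmetric kernel, so its real and imaginary parts are real symmetric operators. After decreasing $c$, one of them has $N\geq c\mu^n$ eigenvalues of one sign and of modulus at least $\alpha/4$. Let $v_1,\dots,v_N$ be corresponding real orthonormal eigenfunctions. The matrix $b^0=\bigl((\mathcal B(\nu)av_i,av_j)\bigr)$ satisfies $|\overline t\cdot b^0t|\geq\frac\alpha4|t|^2$, so all its singular values are at least $\alpha/4$.

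\emph{Step 3: limiting the bandwidth.} The operators $\nu R(\nu):L^2\to H^1$ have norm $O(\mu)$. Therefore $\|v\|_{H^1}\leq C\alpha^{-1}\mu\|v\|$ on the span of the $v_j$. Regard $av_j$ as a function on $\HH$ and put $\phi_j=\mathbf 1_{[0,\kappa\mu]}(D)(av_j)$. This projection preserves reality and the support in $\rho$, and
\[
\Bigl\|\sum t_j(\phi_j-av_j)\Bigr\|\leq C\alpha^{-1}\kappa^{-1}|t| .
\]
For $\kappa$ large, independently of $\mu$, \eqref{eq:contraction} gives $\|b(\nu)-b^0\|\leq\alpha/8$. All singular values of $b(\nu)$ are then at least $\alpha/8\geq e^{-\varepsilon\sigma}$.
\end{proof}

\section{Real resonances}\label{sec:real}

\subsection{From sources to boundary data}

We now show that, for real $\nu$ much larger than the bandwidth, the echo is the scattering form up to an exponentially small error. The rate depends only on $\rho_0$. Fix $0<\delta\leq1$ with $\delta^2+\pi\delta\leq\rho_0/2$.

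\begin{lemma}\label{lem:transfer}
Let $\rho_1>\rho_0$, and let $\nu$ be real and large, with $\operatorname{dist}(\nu,\mathbb Z)\geq1/4$. To each real $\phi\in L^2(\HH)$ of bandwidth $\delta\nu$, supported in $\{\rho\geq\rho_1\}$, one can assign linearly a real $F\in H^\nu(M)$ such that
\[
\bigl|2\nu^2(S_g(\nu)F,F)-(\mathcal B(\nu)\Phi,\Phi)\bigr|\leq e^{-\rho_0\nu}\|\phi\|^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: definition of $F$.} Conjugation by $\cosh^{n/2}\rho$ turns $\Delta_\HH-n^2/4+\nu^2$ into
\[
-\partial_\rho^2+(D^2+\tfrac14)\cosh^{-2}\rho+\nu^2 .
\]
For $D=\xi$, the solution decaying at $+\infty$ is
\[
j(\rho,\xi)=e^{-\nu\rho}\,{}_2F_1\bigl(\tfrac12+i\xi,\tfrac12-i\xi;1+\nu;\tfrac12(1-\tanh\rho)\bigr).
\]
Its Volterra equation gives $|j|\leq\exp\bigl(-\nu\rho+(\xi^2+\frac14)/2\nu\bigr)$ for $\rho\geq0$. Set
\[
\varphi=\frac{2^\nu}{2\nu}\int j(\rho,D)\,\phi(\rho,\cdot)\cosh^{n/2}\!\rho\;d\rho .
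\]
This function on $\HH^n$ has bandwidth $\delta\nu$, and
\begin{equation}\label{eq:varphi}
4^{-\nu}\|\varphi\|^2\leq Ce^{(\delta^2-2\rho_0)\nu}\|\phi\|^2 .
\end{equation}

The defining function $x=2e^{-\rho}$ identifies $B$ with $\HH^n$. Let $f$ be the density on $S^n$ which is $\varphi$ on $B$ in this trivialization, and zero elsewhere. Its Poisson transform is the separated solution built from $j(-\rho,D)$ with leading term $x^{n/2-\nu}\varphi$. The one-dimensional Green's function is $j(-\rho_<)j(\rho_>)/\mathsf w$, where the Wronskian $\mathsf w$ satisfies $j(-\rho)\sim\mathsf w\,e^{\nu\rho}/2\nu$ at $+\infty$. Comparing the two gives
\begin{equation}\label{eq:match}
E_\HH(\nu)f=R_\HH(\nu)\phi\quad\text{on }\{\rho<\rho_1\}.
\end{equation}
The connection formula for ${}_2F_1$ gives the coefficient of $x^{n/2+\nu}$, and so (compare \cite{LY})
\begin{equation}\label{eq:symbol}
q_\nu(f,f)=(m_\nu(D)\varphi,\varphi),\qquad m_\nu(\xi)=\frac{|\Gamma(\frac12+\nu+i\xi)|^2}{|\Gamma(\frac12+i\xi)|^2}.
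\end{equation}
This holds first for $\varphi\in C_c^\infty(\HH^n)$. By approximation and \eqref{eq:flat} it extends to our $\varphi$, and shows that $f\in H^\nu(S^n)$. Define $F=\sum_{\gamma\in G}\gamma f$, a locally finite sum on $\Omega$.

\emph{Step 2: the relative term.} Choose $\chi\in C_c^\infty(X_0)$ equal to one near $\{d_C\leq r_0\}$ and supported in $\{d_C<\rho_0+\rho_1\}$. If $\Psi$ is supported off $\supp\chi$, then
\[
R_*\Psi=(1-\chi)R_0\Psi+R_*[\Delta,\chi]R_0\Psi
\]
for both $R_*=R_g$ and $R_*=R_0$. Subtracting, and using symmetry, we get for two such functions
\[
\bigl((R_g-R_0)\Psi,\Psi'\bigr)=\bigl((R_g-R_0)[\Delta,\chi]R_0\Psi,\,[\Delta,\chi]R_0\Psi'\bigr).
\]
Taking boundary values of this kernel identity gives
\[
2\nu\bigl((S_g-S_0)F,F\bigr)=\bigl((R_g-R_0)[\Delta,\chi]E_0F,\,[\Delta,\chi]E_0F\bigr).
\]
By \eqref{eq:rho}, the preimage of $\supp\chi$ lies in $\{\rho<\rho_1\}$. Summing \eqref{eq:match} over $G$ therefore shows that $E_0F=R_0\Phi$ near $\supp\chi$. Hence
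\[
2\nu^2\bigl((S_g-S_0)F,F\bigr)=(\mathcal B(\nu)\Phi,\Phi).
\]

\emph{Step 3: the background term.} It remains to bound $(S_0F,F)=\sum_\gamma(S_\HH f,\gamma f)$. We have
\[
m_\nu(\xi)\leq\pi^{-1}\Gamma(\nu)\Gamma(\nu+1)\cosh\pi\xi,\qquad|\Gamma(-\nu)|=\frac{\pi}{|\sin\pi\nu|\,\Gamma(\nu+1)} .
\]
With \eqref{eq:Q}, \eqref{eq:symbol} and \eqref{eq:varphi}, these give
\[
|(S_\HH f,f)|\leq\frac{\cosh\pi\delta\nu}{|\sin\pi\nu|}\,4^{-\nu}\|\varphi\|^2\leq Ce^{-3\rho_0\nu/2}\|\phi\|^2 .
\]
All the $\gamma f$ are supported in $\Omega$, where $q_\nu$ is positive by \eqref{eq:flat}. By invariance and the Cauchy--Schwarz inequality, every term $(S_\HH f,\gamma f)$ satisfies the same bound.

To sum the terms, let $\theta_\gamma=\sup_B|\gamma'|$ in the round metric, so that $\sum\theta_\gamma^n<\infty$. In $L^2(S^n)$ we have $\|\gamma f\|\leq\theta_\gamma^\nu\|f\|$. We also have $\|f\|\leq C^\nu\|\phi\|$, because the hyperbolic metric of $B$ is bounded below by a multiple of the round one. For all but finitely many $\gamma$, the distance from $\gamma B$ to $B$ is bounded below, and \eqref{eq:kernel} gives
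\[
|(S_\HH f,\gamma f)|\leq(C'\theta_\gamma)^\nu\|\phi\|^2 .
\]
Outside a finite set independent of $\nu$ we also have $C'\theta_\gamma\leq e^{-2\rho_0}$, and these terms sum to $O(e^{-2\rho_0\nu})\|\phi\|^2$. Thus $|(S_0F,F)|\leq Ce^{-3\rho_0\nu/2}\|\phi\|^2$, which proves the lemma.
\end{proof}

\subsection{Counting the crossings}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $C_1$ be twice the absolute constant in Lemma \ref{lem:harnack}. Choose $\varepsilon>0$ with
\[
4C_1\varepsilon\leq1/8,\qquad128\,C_1\varepsilon\leq\rho_0/2,
\]
and apply Proposition \ref{prop:echo}. Given a large $r$, take $\mu=\delta r/\kappa$. Then $N\geq cr^n$, and the $\phi_j$ have bandwidth $\delta\nu$ for every $\nu\geq r$.

The matrix $b(\nu)$ is holomorphic for $\Re\nu>\sigma_0$, has norm at most one there by \eqref{eq:contraction}, and is real symmetric for real $\nu$. Apply Lemma \ref{lem:harnack} to $\det b(\sigma_0+\cdot)$, with $w_0=\sigma-\sigma_0+i\mu$ and $L=2\varepsilon N$. We find that $\det b$ has at most $C_1\varepsilon Nr$ zeros in $[r,2r]$, and that
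\[
\int_r^{2r}-\log|\det b(\nu)|\,d\nu\leq C_1\varepsilon Nr^2 .
\]
Consider the intervals $(k-\frac12,k+\frac12)\subset[r,2r]$ with $k$ an integer. At most $r/4$ of them contain more than $4C_1\varepsilon N$ zeros, and at most $r/4$ contribute more than $4C_1\varepsilon Nr$ to the integral. At least $r/3$ intervals remain.

In each remaining interval choose $\nu_\pm\in k\pm(\frac14,\frac12)$ with $-\log|\det b(\nu_\pm)|\leq16C_1\varepsilon Nr$. Since $\|b\|\leq1$, at most $N/8$ eigenvalues of $b(\nu_\pm)$ have modulus less than $e^{-\rho_0r/2}$. Choose a sign $\varsigma$ such that $\varsigma b(\nu_-)$ has at least $N/2$ positive eigenvalues. There are at most $N/8$ zeros of $\det b$ in the interval, so $\varsigma b(\nu_+)$ has at least $3N/8$. Consequently both matrices $\varsigma b(\nu_\pm)$ have at least $N/4$ eigenvalues $\geq e^{-\rho_0r/2}$.

The error in Lemma \ref{lem:transfer} is at most $e^{-\rho_0r}\|\phi\|^2$. Each of the two forms $\varsigma S_g(\nu_\pm)$ is therefore positive definite on a space of dimension at least $N/4$. But $\Gamma(-\nu_+)$ and $\Gamma(-\nu_-)$ have opposite signs. By \eqref{eq:Q}, one of the operators $Q_g(\nu_\pm)$ has at least $N/4$ negative eigenvalues.

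Lemma \ref{lem:cross} and Proposition \ref{prop:index} now give at least $N/4-o(r^n)$ real resonances within distance $1/2$ of $n/2-k$. Summing over the $r/3$ intervals proves the theorem.
\end{proof}

\begin{proof}[Proof of parts (i) and (iii) of Theorem \ref{thm:all}]
Part (i) follows from Theorem \ref{thm:real} and the upper bound of \cite{B1}.

Let $n=2$. If $G$ is non-elementary, every component of $M$ is a surface of hyperbolic type. Then $\chi(\overline X)=\chi(M)/2<0$, and (ii) applies.

Otherwise $G$ is cyclic and the core is a closed geodesic. By (i) we may assume that $\iota$ embeds its complement. Then $\iota$ extends to a proper Lipschitz map $X_0\to X$. The image of the core is a rectifiable curve, which cannot disconnect $X$, so $\iota(Y_0)$ is dense and $g$ is hyperbolic. The complement of the core in a small ball is connected, so $\iota$ is a local isometry along the core as well. Being injective on $Y_0$, it is an isometry.

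Finally, let the generator of $G$ have translation length $\ell$ and rotation angle $\theta$. Separation of variables on $X_0$ gives the resonances
\[
-|m|-2j\pm i(2\pi l+m\theta)/\ell,\qquad l,m\in\mathbb Z,\quad j\geq0,\quad2\pi l+m\theta\neq0 .
\]
At least $cr^3$ of these, counted with multiplicity, lie in a disc of large radius $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
Fix $r$ with $\overline{Y_r}\cap K=\emptyset$, and let $\mathbf n$ be the unit normal to $\partial Y_r$ pointing toward the core. For each metric $g$ in the class, define $\iota_g:Y_0\to X_0$ to be the identity on $Y_r$ and
\[
\iota_g\bigl(\exp^{g_0}_y(t\mathbf n)\bigr)=\exp^g_y(t\mathbf n),\qquad y\in\partial Y_r,\quad0\leq t<r .
\]
This map depends continuously on $g$. By the injectivity argument in Lemma \ref{lem:outer}, $g$ is hyperbolic outside the core exactly when $\iota_g$ is a local isometry. This is a closed condition.

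Suppose that $g$ satisfies it. Follow a normal geodesic toward an interior point of $K$ outside the core. The map $\iota_g$ is the identity along it until it reaches the closure of the interior of $K$. Since $\iota_g(Y_0)$ is open, it contains an interior point $y$ of $K$. Let $g'$ be a small perturbation of $g$ near $y$ whose curvature at $y$ is not constant. By degree theory $y\in\iota_{g'}(Y_0)$, so $\iota_{g'}$ is not a local isometry. The closed set therefore has empty interior.
\end{proof}

\appendix
\section{Estimates for bounded analytic functions}

The following form of Harnack's inequality converts a lower bound at one point, possibly very near the imaginary axis, into information on the real axis.

\begin{lemma}\label{lem:harnack}
Let $f$ be holomorphic in $\Re w>0$ with $|f|\leq1$. Suppose that $|f(w_0)|\geq e^{-L\Re w_0}$ at a point with $|w_0|\leq r$. Then, with an absolute constant $C$, the function $f$ has at most $CLr$ zeros in $[r/2,2r]$, and
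\[
\int_{r/2}^{2r}-\log|f(x)|\,dx\leq CLr^2 .
\]
\end{lemma}

\begin{proof}
Write $-\log|f(w)|=\sum_a\mathcal G(w,a)+H(w)$, where $a$ runs over the zeros, $H\geq0$ is harmonic, and
\[
\mathcal G(w,a)=\log\Bigl|\frac{w+\overline a}{w-a}\Bigr|=\frac12\log\Bigl(1+\frac{4\,\Re w\,\Re a}{|w-a|^2}\Bigr).
\]
Put $m(a)=\Re a/(r+|a|)^2$. Since $\mathcal G(w_0,a)\geq2\,\Re w_0\,\Re a/|w_0+\overline a|^2$, the hypothesis gives
\[
\sum_am(a)\leq L/2,\qquad H(w_0)\leq L\,\Re w_0 .
\]
A zero in $[r/2,2r]$ has $m(a)\geq1/(18r)$, which proves the first claim.

Next, $\int_{r/2}^{2r}\mathcal G(x,a)\,dx\leq Cr^2m(a)$. Indeed, if $\Re a\leq r/4$ or $|a|\geq4r$, then $|x-a|\geq c(r+|a|)$, and we use $\log(1+t)\leq t$. In the remaining case the integral is $O(r)$ and $m(a)\geq c/r$.

Finally, for $x\in[r/2,2r]$ and real $y$,
\[
\frac{x}{x^2+y^2}\leq\frac{Cr}{\Re w_0}\cdot\frac{\Re w_0}{|w_0-iy|^2}.
\]
The Herglotz representation of $H$, including its term proportional to $\Re w$, then gives $H(x)\leq CrH(w_0)/\Re w_0\leq CLr$. Adding the two contributions proves the second claim.
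\end{proof}

\end{document}
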